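\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\house}{house}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\bu}{\mathbf u}
\newcommand{\bc}{\mathbf c}
\newcommand{\bn}{\mathbf n}

\title{Small algebraic integers and universal finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-.5in}

\begin{abstract}
We prove that the universal finiteness of small pseudo-Anosov dilatations is a property of algebraic integers in general. Fix $P$, and consider the algebraic integers, of all degrees $d$, whose conjugates have modulus at most $P^{1/d}$. Once a degeneracy caused by roots of unity is removed, their minimal polynomials all arise from a finite list of polynomials in several variables, by substituting powers of one variable and discarding cyclotomic factors. In particular, the number of these algebraic integers grows only polynomially with $d$. The result is an inverse theorem for the Schinzel--Zassenhaus inequality, and it implies that inequality.
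\end{abstract}

\section{Introduction}

The \emph{house} of an algebraic integer $\alpha$ is the largest modulus of its conjugates. For $P>1$, put
\[ \A_P=\left\{\alpha \text{ an algebraic integer} \ \middle|\ 1<\house(\alpha)\le P^{1/\deg\alpha}\right\}. \]
By Kronecker's theorem, the first inequality excludes only $0$ and the roots of unity. We call the elements of $\A_P$ \emph{small algebraic integers}. Polynomials with few terms provide many examples: if $0\le n_i\le n/2$ and $\sum|g_i|\le L$, then every root of $t^n-\sum g_it^{n_i}\in\Z[t]$ has modulus at most $L^{2/n}$.

Call $\alpha$ \emph{nondegenerate} if no quotient of two distinct conjugates is a root of unity, and let $\A_P^\circ\subset\A_P$ be the set of nondegenerate elements. Little is lost by passing to this subset. Given $\alpha\in\A_P$ of degree $d$, group the conjugates into blocks, two being in the same block when their quotient is a root of unity. The blocks have a common size $s$. The product $\gamma$ of the block containing $\alpha$ is nondegenerate of degree $d/s$, so
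\begin{equation}\label{eq:reduce}
\gamma=\zeta\alpha^s\in\A_P^\circ\qquad\text{for a root of unity }\zeta\in\Q(\alpha).
\end{equation}

A \emph{specialization} of a Laurent polynomial $G(x_1,\dots,x_k)$ is a Laurent polynomial $G(t^{\bn})=G(t^{n_1},\dots,t^{n_k})$ with $\bn\in\Z^k$. If it is nonzero, its \emph{noncyclotomic part} is the monic polynomial left after removing all constant, monomial and cyclotomic factors. Our main theorem says that finitely many polynomials generate all of $\A_P^\circ$.

\begin{theorem}\label{T:main}
For each $P>1$ there are a finite set $\F_P$ of Laurent polynomials with integer coefficients and a constant $L=L(P)$ with the following property. The minimal polynomial of any $\alpha\in\A_P^\circ$ is the noncyclotomic part of a specialization $G(t^{\bn})$, where $G\in\F_P$ and $|n_i|\le L\deg\alpha$ for all $i$.
\end{theorem}

The statement was suggested by the theory of pseudo-Anosov homeomorphisms. We describe this connection first, and then turn to the arithmetic consequences.

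\subsection{Small dilatations}

Let $\Psi_P$ be the set of pseudo-Anosov homeomorphisms $\phi:S\to S$, on all surfaces with $\chi(S)<0$, whose dilatations satisfy $\lambda(\phi)^{|\chi(S)|}\le P$. Farb, Leininger and Margalit \cite{FLM} proved that these maps, punctured at their singularities, have only finitely many mapping tori. Through McMullen's Teichm\"uller polynomial \cite{Mc1}, their theorem has an algebraic form, stated by Hironaka \cite[\S2]{Hi}: the dilatations occurring in $\Psi_P$ are roots of specializations of finitely many polynomials. The same holds for the spectral radii $\lambda$ of $n\times n$ Perron--Frobenius matrices with $\lambda^n\le P$; see Ham--Song \cite{HS} and McMullen \cite{Mc2}.

All of these arguments start from a nonnegative matrix of size $O(1/\log\lambda)$. Theorem~\ref{T:main} shows that neither a surface nor a matrix is needed. Perron numbers are nondegenerate, so we obtain the following.

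\begin{corollary}\label{C:dil}
Let $\lambda>1$ be the dilatation of a pseudo-Anosov homeomorphism of any surface, or more generally any Perron number. If $\lambda^{\deg\lambda}\le P$, then the minimal polynomial of $\lambda$ is the noncyclotomic part of a specialization of an element of $\F_P$.
\end{corollary}

Since $\deg\lambda(\phi)\le3|\chi(S)|$, this covers $\Psi_{P^{1/3}}$. It places no restriction on the topology of $S$, and it applies equally to expansion factors of fully irreducible automorphisms of free groups.

\subsection{Lacunary polynomials}

The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. Specialization does not increase length, so \eqref{eq:reduce} gives a statement about all small algebraic integers.

\begin{corollary}\label{C:length}
There is $L=L(P)$ so that every $\alpha\in\A_P$, after multiplication by a root of unity, is a root of a nonzero integer polynomial of length at most $L$ and degree at most $L\deg\alpha$.
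\end{corollary}

\subsection{Counting}

Elements of $\A_P$ have Mahler measure at most $P$. The bound of Dubickas and Konyagin \cite{DK} for the number of integer polynomials of degree $d$ and bounded measure is exponential in $d$. On the other hand, Theorem~\ref{T:main} leaves only $d^{O(1)}$ choices for $\gamma$ in \eqref{eq:reduce}, and there are $d^{O(1)}$ choices for $s$ and $\zeta$.

\begin{corollary}\label{C:count}
There is $C=C(P)$ so that, for $d\ge2$, the set $\A_P$ has at most $d^C$ elements of degree at most $d$. In particular, the matrices in $\mathrm{Sp}(2g,\Z)$ of spectral radius at most $P^{1/g}$ have only $g^{O(1)}$ different eigenvalues altogether.
\end{corollary}

Irreducibility matters here. The number of products of cyclotomic polynomials of total degree $d$ is already $\exp((c+o(1))\sqrt d)$ with $c>0$ \cite{BoM}.

\subsection{The problems of Schinzel--Zassenhaus and Lehmer}

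Schinzel and Zassenhaus \cite{SZ} conjectured that $\A_P$ is empty when $P$ is close to $1$. Dimitrov \cite{Di} proved this for $P<2^{1/4}$. Theorem~\ref{T:main} describes what lies beyond the gap, and it also implies that there is a gap. Indeed, Dobrowolski, Lawton and Schinzel \cite{DLS} proved that a monic integer polynomial with $k$ nonzero terms has Mahler measure either $1$ or at least $1+c(k)$, where $c(k)>0$. Since $M(\gamma)=M(\alpha)$ in \eqref{eq:reduce}, we get
\[ \house(\alpha)^{\deg\alpha}\ge M(\alpha)\ge1+c'(P)\qquad\text{for all }\alpha\in\A_P, \]
with $c'(P)>0$. Our proof does not use Dimitrov's theorem, but it does not give an explicit constant either. It also leaves Lehmer's problem open. The following question, in the spirit of Boyd \cite{Bo}, is a stronger form of that problem.

\begin{question}
Do the nondegenerate reciprocal algebraic integers with $1<M(\alpha)\le P$ also come from finitely many polynomials?
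\end{question}

\subsection{Minimizers}

The largest root of $t^d-t-1$ is a Perron number of degree $d$ lying in $\A_3^\circ$. The next statement therefore follows from Theorem~\ref{T:main}.

\begin{corollary}
For each $d\ge2$, choose a nondegenerate algebraic integer of degree $d$ with least house greater than $1$. The minimal polynomials of these numbers are noncyclotomic parts of specializations of finitely many polynomials, and a single polynomial accounts for infinitely many of them.
\end{corollary}

We do not identify these polynomials, and we do not determine the least dilatation in any genus.

\subsection{Outline of the proof}

Let $\alpha\in\A_P^\circ$ have conjugates $\alpha_1,\dots,\alpha_d$. Write
\[ F(t)=\prod_i(1-\alpha_it)=\prod_{k\ge1}(1-t^k)^{a_k},\qquad p_n=\sum_i\alpha_i^n=\sum_{k\mid n}ka_k, \]
with $a_k\in\Z$. If $F(t)$ were $\det(1-tA)$ for a nonnegative matrix $A$, then $a_k$ would count closed orbits in a directed graph of bounded complexity, and only boundedly many $a_k$ with $k=O(d)$ would be nonzero. Our aim is to recover this sparseness without positivity, after dividing $F$ by a quotient of cyclotomic polynomials of degree $O(d)$. The quantity that governs the argument is the \emph{energy} $\sum_{n\le X}p_n^2/n$.

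\medskip
\emph{Step 1:} An integral power series whose energy is much less than $X$ agrees, to order $X$, with a cyclotomic quotient of small degree [Proposition~\ref{P:light}]. The reason is that its Schur functions are integers, while Cauchy's identity bounds the sum of their squares.

\smallskip
\emph{Step 2:} For larger energy, we split the product according to the valuations of $k$, one prime at a time, until Step 1 applies. This gives a cyclotomic approximation whose degree is controlled by the energy [Theorem~\ref{T:approx}].

\smallskip
\emph{Step 3:} The discriminant shows that the energy of $F$ at $X=d$ is $O(d\log d)$, and we must remove the logarithm. Resultants between $\alpha$, its powers, and its multiples by roots of unity show that a large energy would be much larger than the degree of the approximation [Proposition~\ref{P:cells}].

\smallskip
\emph{Step 4:} The resultants of $F$ with cyclotomic polynomials are nonzero integers. A maximum principle then shows that the numerator of the approximation has little energy. Comparing $\alpha$ with $-\alpha$ and $\pm\alpha^2$ does the same for the denominator. Thus the energy is $O(d)$ [Theorem~\ref{T:energy}].

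\smallskip
\emph{Step 5:} The quotient of $F$ by its approximation is now a rational function of degree $O(d)$ with a sparse Taylor expansion. Linear algebra gives it a numerator and a denominator of bounded length [Proposition~\ref{P:sparse}], and a theorem of Bombieri and Zannier removes their common factors.

\medskip
Several ideas come from earlier work. Fej\'er kernels were applied to resultants by Blanksby and Montgomery \cite{BlM}, and the comparison of $\alpha$ with its prime powers is due to Dobrowolski \cite{Do}. Dimitrov \cite{Di} showed how to turn congruences between traces into integral power series and apply a rationality criterion; Step 1 is a finite criterion of this kind. The splitting in Step 2 is modeled on arguments of Koukoulopoulos--Maynard \cite{KM} and Green--Walker \cite{GW}. The use of $-\alpha$ and $\pm\alpha^2$ is taken from Beukers and Smyth \cite{BS}.

\section{Gauss sequences}

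Throughout, $\ell$ is a prime, $v_\ell$ is its valuation, and $r$ is a prime power. The functions of M\"obius, Euler and von Mangoldt are $\mu,\varphi,\Lambda$, and $\tau$ is the divisor function. Implied constants are absolute until Section~\ref{S:traces}.

\subsection{Degree and energy}

Let $\bu_k$ be the sequence of power sums of the $k$th roots of unity, so that $(\bu_k)_n=k$ if $k\mid n$ and $(\bu_k)_n=0$ otherwise. Let $\bc_q$ be the sequence of power sums of the primitive $q$th roots of unity. A \emph{Gauss sequence} is a sequence $x=(x_n)_{n\ge1}$ of the form $\sum_ka_k\bu_k$ with $a_k\in\Z$. Equivalently,
\[ \exp\Big(-\sum_nx_nt^n/n\Big)=\prod_k(1-t^k)^{a_k} \]
has integer coefficients. We call $a_k=\frac1k\sum_{j\mid k}\mu(j)x_{k/j}$ the \emph{exponent} at $k$. Two Gauss sequences \emph{agree up to $X$} if their terms, or equivalently their exponents, coincide at all indices at most $X$.

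A Gauss sequence $\sigma$ is \emph{cyclotomic} if it has finitely many nonzero exponents. In that case
\[ \sigma=\sum_qe_q\bc_q,\qquad e_q=\sum_{q\mid k}a_k,\qquad a_k=\sum_{k\mid q}\mu(q/k)e_q. \]
We regard $\sigma$ as the signed measure with weight $e_q$ at each root of unity of order $q$, and write $\sigma=\sigma^+-\sigma^-$ for its positive and negative parts. The \emph{mass} of $\sigma$ on a set of orders is the sum of $|e_q|\varphi(q)$ over that set. The total mass is $\deg\sigma$. It is a norm, which we also use for real combinations of the $\bc_q$. By Vandermonde's determinant,
\begin{equation}\label{eq:unique}
\text{if $\sigma$ and $\sigma'$ agree up to $\deg\sigma+\deg\sigma'$, then $\sigma=\sigma'$.}
\end{equation}

For real $X\ge1$ and an integer $m\ge1$, define the \emph{energies}
\[ H_X(x)=\sum_{n\le X}\frac{x_n^2}n,\qquad H_X(x;m)=\sum_{n\le X,\ m\mid n}\frac{x_n^2}n. \]
Let $D_X(x)$ be the least degree of a cyclotomic sequence that agrees with the Gauss sequence $x$ up to $X$. It is subadditive in $x$.

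\subsection{Projections}

Let $\pi_{\ell,v}$ be the operator that deletes the exponents at all $k$ with $v_\ell(k)>v$. Thus $\pi_{\ell,-1}=0$, and for $v\ge0$ we have $(\pi_{\ell,v}x)_n=x_{n'}$, where $n'$ is the largest divisor of $n$ with $v_\ell(n')\le v$. From $\bc_q=\sum_{k\mid q}\mu(q/k)\bu_k$ we find, for $v\ge0$, that
\begin{equation}\label{eq:contract}
\pi_{\ell,v}\bc_q\quad
\begin{cases}
\text{equals }\bc_q&\text{if }v_\ell(q)\le v,\\
\text{has degree }\varphi(q)/(\ell-1)&\text{if }v_\ell(q)=v+1,\\
\text{vanishes}&\text{if }v_\ell(q)\ge v+2.
\end{cases}
\end{equation}
So $\pi_{\ell,v}$ does not increase degree.

The operator $\Pi_{\ell,v}=\pi_{\ell,v}-\pi_{\ell,v-1}$ keeps the exponents with $v_\ell(k)=v$. It at most doubles degree, and $(\Pi_{\ell,v}x)_n=0$ when $v_\ell(n)<v$. Let $g_v$ be the part of $H_X(x)$ coming from the $n$ with $v_\ell(n)=v$, and set $g_{-1}=0$. The formula for the terms gives
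\begin{equation}\label{eq:cell}
H_X(\Pi_{\ell,v}x)\le\frac\ell{\ell-1}\left(\sqrt{g_v}+\sqrt{g_{v-1}/\ell}\right)^2.
\end{equation}

For $r=\ell^j$, the sequence $x^{[r]}=x-\pi_{\ell,j-1}x$ keeps the exponents at multiples of $r$. It is supported on multiples of $r$, and
\begin{equation}\label{eq:r}
H_X(x^{[r]})\le2H_X(x;r)+\frac2{\ell-1}H_X(x;r/\ell).
\end{equation}
Sum this over $r\le X$, using $\sum_{r\mid n}\Lambda(r)=\log n$ and $\sum_{\ell\le X}(\log\ell)/\ell\ll\log X$. For $X\ge2$ we get
\begin{equation}\label{eq:cover}
\sum_r\Lambda(r)H_X(x^{[r]})\ll H_X(x)\log X.
\end{equation}

Finally, let $x^{(\ell)}$ be the Gauss sequence whose exponent at $k$ is $a_{\ell k}$. Then
\begin{equation}\label{eq:root}
\ell x^{(\ell)}_n=x^{[\ell]}_{\ell n}=x_{\ell n}-x_n+x^{[\ell]}_n,\qquad
H_X(x^{(\ell)})=\frac1\ell H_{\ell X}(x^{[\ell]})\le\frac4\ell H_{\ell X}(x).
\end{equation}

\section{Resultants and positive kernels}

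For real $s>0$, let $K_s(z)=1+2\sum_{1\le n\le s}(1-n/s)\re z^n$ be the Fej\'er kernel. By Poisson summation, $K_s(1)\ge s$ and $K_s\ge0$ on the unit circle, hence on the closed unit disk. Put
\begin{equation}\label{eq:kappa}
\kappa_N(z)=\sum_{n\le N}\Big(1-\frac nN\Big)^2\frac{\re z^n}n=\int_0^N\frac{K_s(z)-1}{s^2}\,ds.
\end{equation}
For $|z|<1$, the same integral over $(0,\infty)$ equals $-\log|1-z|$. Hence $\kappa_N(z)\le-\log|1-z|+1/N$ on the closed disk. If $|\beta|,|\beta'|\le R$, then $|\beta-\beta'|\le R\,|1-\beta\overline{\beta'}/R^2|$, and so
\begin{equation}\label{eq:point}
\kappa_N(\beta\overline{\beta'}/R^2)\le-\log|\beta-\beta'|+\log R+1/N.
\end{equation}
For $N,R\ge1$, define a positive semidefinite form on real sequences by
\[ \langle x,y\rangle_{N,R}=\sum_{n\le N}\Big(1-\frac nN\Big)^2R^{-2n}\,\frac{x_ny_n}n. \]

\begin{lemma}\label{L:res}
Let $x$ and $y$ be the power sums of the roots of monic integer polynomials of degrees $m$ and $m'$, all of these roots lying in $|z|\le R$. If the polynomials are coprime, then
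\[ \langle x,y\rangle_{N,R}\le mm'(\log R+1/N). \]
If the first polynomial is squarefree, then $\|x\|_{N,R}^2\le m^2(\log R+1/N)+m(1+\log N)$.
\end{lemma}

\begin{proof}
The form is the sum of $\kappa_N(\beta\overline{\beta'}/R^2)$ over pairs of roots. Apply \eqref{eq:point}, and use that the resultant, or the discriminant, is a nonzero integer. In the second case, each diagonal term is at most $1+\log N$.
\end{proof}

\begin{lemma}\label{L:gain}
If $\sigma$ is cyclotomic of degree $m$ with $0<m\le X$, then $H_X(\sigma)\ge m\log(X/m)-2m$.
\end{lemma}

\begin{proof}
Use the form with $N=X$ and $R=1$, and let $\nu=\sigma^++\sigma^-$. By Lemma~\ref{L:res},
\begin{equation}\label{eq:abs}
\|\nu\|^2=\|\sigma\|^2+4\langle\sigma^+,\sigma^-\rangle\le H_X(\sigma)+m^2/X.
\end{equation}
The sum of $K_s(\xi\overline{\xi'})-1$ over pairs of points of $\nu$, counted with multiplicity, is $2\sum_{n\le s}(1-n/s)\nu_n^2\ge0$. Keeping only the diagonal values of $K_s$ shows that it is also at least $ms-m^2$. By \eqref{eq:kappa},
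\[ \|\nu\|^2\ge\int_m^X\frac{ms-m^2}{s^2}\,ds\ge m\log(X/m)-m.\qedhere \]
\end{proof}

\begin{lemma}\label{L:double}
Let $x$ be the power sums of the roots of a real polynomial of degree $m$, all of whose roots lie in $|z|\le R$, where $R\ge1$. Then
\[ \sum_{n\ge1}x_n^2R^{-2n}e^{-n/X}\ll m^2+\sum_{n\le X}x_n^2. \]
\end{lemma}

\begin{proof}
With $z=\beta\overline{\beta'}/R^2$ running over pairs of roots, let
\[ S(u)=\sum_z\re\frac{1+ze^{-u/X}}{1-ze^{-u/X}}=m^2+2\sum_nx_n^2R^{-2n}\re e^{-un/X}. \]
This is positive and harmonic on $\re u>0$, so $S(1)\le4S(4)$ by Harnack's inequality. Also $S(4)\le m^2+2\sum_{n\le X}x_n^2+e^{-3}S(1)$, and $4e^{-3}<1$.
\end{proof}

\section{Cyclotomic approximation I: small energy}

\begin{proposition}\label{P:light}
There is an absolute constant $\delta\in(0,1)$ with the following property. Let $x$ be a Gauss sequence with $H=H_X(x)\le\delta X$. Let $Y\ge X$, and suppose that $|x_n|\le X/4$ for $X<n\le Y$. Then $x$ agrees up to $Y$ with a cyclotomic sequence $\sigma$ satisfying
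\[ \deg\sigma\le\min\left\{\frac X{12},\ \frac{2H}{\log(X/H)}\right\}, \]
where the second quantity is read as $0$ if $H=0$.
\end{proposition}

\begin{proof}
We first treat a Gauss sequence $y$ whose exponents vanish at even indices, and whose energy $H'=H_Z(y)$ is at most $6\delta Z$. We claim that $y$ agrees up to $Z/3$ with a cyclotomic sequence of degree at most $4H'$. This is clear if $y$ vanishes up to $Z$. Otherwise its first nonzero term $y_k$ is a multiple of $k$, so $H'\ge1$ and $Z$ is large.

Specialize the ring of symmetric functions by sending the $n$th power sum to $y_n$ for $n\le Z$, and to $0$ for $n>Z$. The complete and elementary functions $\mathsf h_n$ and $\mathsf e_n$ become integers for $n\le Z$. Cauchy's identity \cite[I.4]{Ma} gives
\[ \sum_\omega s_\omega^2=e^{H'}, \]
where $s_\omega$ is the Schur function of the partition $\omega$. Put $N=\lfloor Z/2\rfloor$, and let $S$ be the matrix of hook Schur functions
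\[ s_{(i|j)}=\sum_{b=0}^j(-1)^b\mathsf h_{i+b+1}\mathsf e_{j-b},\qquad0\le i,j<N. \]
It is an integer matrix, and it has the same rank $m$ as the Hankel matrix $(\mathsf h_{i+b+1})_{0\le i,b<N}$. By Giambelli's formula \cite[I.3, Example 9]{Ma}, the minors of $S$ are, up to sign, Schur functions of distinct partitions. The product of the squares of the nonzero singular values $\varsigma_i$ of $S$ is a positive integer. Hence, by Cauchy--Binet,
\[ 2^m\le\prod_{i=1}^m2\varsigma_i\le\det(I+SS^{\mathsf T})\le e^{H'}. \]
Thus $m\le2H'$, and $8m<N$ if $\delta$ is small.

A dependence among the first $m+1$ columns of the Hankel matrix gives $U,V\in\Q[t]$ of degree at most $m$, with constant term $1$, such that $\sum\mathsf h_nt^n\equiv U/V\pmod{t^{N+1}}$. Taking logarithms,
\[ y_n=\sum_\beta e(\beta)\beta^n\qquad(n\le N), \]
where $e$ is an integer valued, Galois invariant function on $\overline\Q^{\times}$ with $\sum|e(\beta)|\le2m$. Our assumption on the exponents says that $y_{2n}=y_n$. Since $N/2\ge4m$, Vandermonde's determinant shows that $e$ equals its pushforward under squaring. Squaring therefore permutes the finite support of $e$, which must consist of roots of unity. This proves the claim.

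Now write $x=\sum_v\Pi_{2,v}x$. By \eqref{eq:cell}, the energies of the summands add up to at most $6H$. The power series of $\Pi_{2,v}x$ is obtained by the substitution $t\mapsto t^{2^v}$ from that of a sequence with exponents only at odd indices. This substitution multiplies indices, energy and degree by $2^v$. Applying the claim with $Z=X/2^v$ and summing, we get a cyclotomic $\sigma$ of degree at most $24H\le X/12$ that agrees with $x$ up to $X/3$.

If $k$ is the first index with $x_k\ne\sigma_k$, then $k$ divides $x_k-\sigma_k$. So $|x_k|\ge k-\deg\sigma>X/4$. For $n\le X$ we have $|x_n|\le\sqrt{XH}\le X/4$, and therefore $k>Y$. Finally, if $\sigma\ne0$, Lemma~\ref{L:gain} gives
\[ H\ge\deg\sigma\cdot\Big(\log\frac X{24H}-2\Big)\ge\tfrac12\deg\sigma\cdot\log\frac XH.\qedhere \]
\end{proof}

\section{Cyclotomic approximation II: arbitrary energy}

The goal of this section is the following theorem. It is important later that the exponent $1/3$ is less than $1$, and that $K$ does not depend on $A$ in part (b).

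\begin{theorem}\label{T:approx}
There is an absolute constant $K$ so that, for every Gauss sequence $x$ and every $X\ge1$, the bound
\[ D_Y(x)\le K\,H_X(x)\left(1+H_X(x)/X\right)^{1/3} \]
holds in each of the following cases:
\begin{enumerate}
\item[(a)] $Y=X$;
\item[(b)] $X\le Y\le AX$, $H_Y(x)\le AX$, and $|x_n|\le\eta X$ for all $n\le Y$. Here $A\ge1$ is arbitrary and $\eta=\eta(A)>0$.
\end{enumerate}
\end{theorem}

\subsection{Splitting}

Fix $X$ and write $E(y)=H_X(y)/X$. Call $y$ \emph{light} if $E(y)\le\delta$ and \emph{heavy} otherwise. Its \emph{weight} is
\[ \wt(y)=E(y)\max\{E(y)^{1/4},\ \delta^{1/4}/2\}. \]
For heavy $y$ and a prime $\ell$, define $g_v$ as in \eqref{eq:cell}. Let $m_\ell(y)$ be an index $v$ at which $g_v$ is largest, and put $\nu_\ell(y)=1-\max_vg_v/H_X(y)$.

\begin{lemma}\label{L:split}
There is an absolute constant $C_0$ so that, for heavy $y$ and $\nu=\nu_\ell(y)$,
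\[ \sum_v\wt(\Pi_{\ell,v}y)\le\Big(1-\frac\nu8+\frac{C_0}\ell\Big)\wt(y),\qquad
\sum_{v\ne m_\ell(y)}E(\Pi_{\ell,v}y)\le4\Big(\nu+\frac1\ell\Big)E(y). \]
\end{lemma}

\begin{proof}
The second inequality is immediate from \eqref{eq:cell}. For the first, rescale the $g_v$ to have sum $1$, and put $g_v'=E(\Pi_{\ell,v}y)/E(y)$. Let $\psi(s)=s\max\{s^{1/4},1/2\}$. As $y$ is heavy, $\wt(\Pi_{\ell,v}y)\le\psi(g_v')\wt(y)$.

By Cauchy--Schwarz, $\sum\sqrt{g_vg_{v-1}}\le3\sqrt\nu$. So \eqref{eq:cell} gives $\sum\max\{g_v'-g_v,0\}\ll\sqrt{\nu/\ell}+1/\ell$. The function $\psi$ is increasing, and Lipschitz on bounded sets. Moreover $\sum\psi(g_v)\le\max\{(1-\nu)^{1/4},1/2\}\le1-\nu/4$. Therefore
\[ \sum_v\psi(g_v')\le1-\nu/4+O\big(\sqrt{\nu/\ell}+1/\ell\big)\le1-\nu/8+C_0/\ell.\qedhere \]
\end{proof}

\subsection{Gluing}

The next lemma assembles an approximation from overlapping pieces. Its proof is an $L^1$ form of the Efron--Stein inequality \cite{ES}.

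\begin{lemma}\label{L:glue}
Let $y$ be a Gauss sequence with finitely many nonzero exponents, let $k_0\ge1$ be an integer, and let $Y\ge X$. Suppose that for every pair $(\ell,v)$ with $v\ne v_\ell(k_0)$, the sequence $\Pi_{\ell,v}y$ agrees up to $Y$ with a cyclotomic $\sigma_{\ell,v}$ of degree at most $X/12$. Then
\[ D_Y(y)\le4\sum_{\ell,v}\deg\sigma_{\ell,v}+\max_{n\le Y}|y_n|. \]
\end{lemma}

\begin{proof}
By \eqref{eq:unique}, only finitely many $\sigma_{\ell,v}$ are nonzero, and
\[ \Pi_{\ell,v}\sigma_{\ell,v}=\sigma_{\ell,v},\qquad\Pi_{\ell',v'}\sigma_{\ell,v}=\Pi_{\ell,v}\sigma_{\ell',v'}. \]
So for $k\ne k_0$, the exponent of $\sigma_{\ell,v_\ell(k)}$ at $k$ is the same for all $\ell$ with $v_\ell(k)\ne v_\ell(k_0)$. Let $\sigma$ have these exponents, together with the exponent of $y$ at $k_0$. Then $\sigma$ is cyclotomic, it agrees with $y$ up to $Y$, and $\Pi_{\ell,v}\sigma=\sigma_{\ell,v}$.

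For a prime $\ell$ and $m=v_\ell(k_0)$, let $J_\ell$ be the operator that applies $\pi_{\ell,m}$ and then sets to zero the terms whose index is not divisible by $\ell^m$. The second operation averages a measure over rotations by $\ell^m$th roots of unity. Hence $J_\ell$ does not increase degree. It fixes $\Pi_{\ell,m}\sigma$, so
\[ \deg(\sigma-J_\ell\sigma)\le2\deg(\sigma-\Pi_{\ell,m}\sigma)\le2\sum_{v\ne m}\deg\sigma_{\ell,v}. \]
Apply $J_\ell$ in turn for every prime dividing $k_0$ or an order occurring in $\sigma$. The result is $c\,\bu_{k_0}$, where $c=\sigma_{k_0}/k_0$. By telescoping,
\[ \deg(\sigma-c\,\bu_{k_0})\le2\sum_{\ell,v}\deg\sigma_{\ell,v}. \]
If $k_0\le Y$, then $\deg(c\,\bu_{k_0})=|y_{k_0}|$ and we are done. If $k_0>Y$, let $c'$ be a nearest integer to $c$. The sequence $\sigma-c'\bu_{k_0}$ still agrees with $y$ up to $Y$. Its degree is at most twice that of $\sigma-c\,\bu_{k_0}$, since $|e-c'|\le2|e-c|$ for every integer $e$.
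\end{proof}

\subsection{The decomposition}

\begin{proof}[Proof of Theorem~\ref{T:approx}]
We may delete the exponents of $x$ beyond $Y$. Let $E=E(x)$ and $B=B_0(1+E)^4$, where $B_0$ is a large absolute constant. Put $\theta_\ell=\sqrt{\log\ell}/\ell$. To \emph{split} a sequence $y$ at $\ell$ is to replace it by the nonzero sequences $\Pi_{\ell,v}y$. We split $x$ into pieces in two stages, and never split a light piece.

In the first stage, for each prime $\ell\le B$ in turn, we split every heavy piece at $\ell$. By Lemma~\ref{L:split}, the total weight is then at most
\begin{equation}\label{eq:weight}
\wt(x)\prod_{\ell\le B}(1+C_0/\ell)\le E(1+E)^{1/4}(\log B)^{O(1)}\ll E(1+E)^{1/3}.
\end{equation}

In the second stage, whenever a heavy piece $y$ has $\nu_\ell(y)>\theta_\ell$ for some $\ell>B$, we split it at one such $\ell$. If $B_0$ is large, the new pieces have total weight at most $(1-\theta_\ell/16)\wt(y)$. Necessarily $\ell\le X$, and heavy pieces have weight at least $\delta^{5/4}$, so the process stops. The total weight still satisfies \eqref{eq:weight}. In particular, for $B_0$ large, every final piece has $E(y)\le\wt(y)^{4/5}\le B^{1/3}$.

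We next show that in case (b), for suitable $\eta$, every final piece satisfies
\begin{equation}\label{eq:entries}
|y_n|\le X/8\qquad(n\le Y).
\end{equation}
Let $\mathcal S$ be the set of primes used in producing $y$. Here $E\le A$, so $B=O_A(1)$. The decrease of weight in the second stage then gives $\sum_{\ell\in\mathcal S}\theta_\ell=O_A(1)$. Each nonzero term of $y$ has the form
\[ y_n=\sum_{j\mid j_0}\mu(j)x_{n'/j},\qquad j_0\mid n'\mid n, \]
where $j_0$ is a product of distinct primes of $\mathcal S$. We have
\[ \sum_{j\mid j_0}\frac{\sqrt{\log j}}j\le\prod_{\ell\in\mathcal S}\Big(1+\frac{1+\sqrt{\log\ell}}\ell\Big)=O_A(1). \]
So for any $J\ge2$, Cauchy--Schwarz on the terms with $j>J$ gives
\[ |y_n|\le J\eta X+\Big(H_Y(x)\,Y\sum_{j\mid j_0,\ j>J}\frac1j\Big)^{1/2}\le\left(J\eta+O_A\big((\log J)^{-1/4}\big)\right)X. \]
Choosing $J$ and then $\eta$ proves \eqref{eq:entries}.

Since $E(y)\ll\wt(y)$, it remains by \eqref{eq:weight} to prove $D_Y(y)\ll H_X(y)$ for each final piece. For light pieces this is Proposition~\ref{P:light}.

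Let $y$ be heavy, and put $k_0=\prod_\ell\ell^{m_\ell(y)}$; the factors with $\ell>X$ are $1$. Consider $\Pi_{\ell,v}y$ with $v\ne m_\ell(y)$. It is zero for $\ell\le B$, because $y$ has already been split at $\ell$. For $\ell>B$, Lemma~\ref{L:split} gives
\[ \sum_{v\ne m_\ell(y)}E(\Pi_{\ell,v}y)\le8\theta_\ell E(y)\le\ell^{-1/2}\le\delta. \]
In case (b), the terms of $\Pi_{\ell,v}y$ up to $Y$ are at most $X/4$ in absolute value, by \eqref{eq:entries}. So in both cases Proposition~\ref{P:light} supplies the sequences $\sigma_{\ell,v}$ of Lemma~\ref{L:glue}, and
\[ \sum_{\ell,v}\deg\sigma_{\ell,v}\ll H_X(y)\sum_\ell\frac{\theta_\ell}{\log\ell}=H_X(y)\sum_\ell\frac1{\ell\sqrt{\log\ell}}\ll H_X(y). \]
Also $\max_{n\le Y}|y_n|$ is at most $\sqrt{XH_X(y)}$ in case (a) and at most $X/8$ in case (b). Both are $O(H_X(y))$ because $y$ is heavy. Lemma~\ref{L:glue} completes the proof.
\end{proof}

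\section{Traces of a small algebraic integer}\label{S:traces}

From now on $\alpha\in\A_P^\circ$ has degree $d$, conjugates $\alpha_i$, and trace sequence $p_n=\sum_i\alpha_i^n$. This is a Gauss sequence. Put
\[ R=P^{1/d},\qquad\E=1+H_d(p)/d. \]
Implied constants may depend on $P$, and $o(1)$ refers to $d\to\infty$. There are finitely many $\alpha\in\A_P$ of each degree, so we always assume that $d$ is large in terms of the fixed parameters.

\subsection{First estimates}

\begin{lemma}\label{L:first}
Fix $A\ge1$ and $\eta>0$.
\begin{enumerate}
\item[(i)] $\E\ll\log d$.
\item[(ii)] $H_{Ad}(p;m)\ll_A(\E/m+1)d$ for all $m\ge1$, and $H_{Ad}(p^{[r]})\ll_A(\E/r+1)d$ for all $r$.
\item[(iii)] There are $O_{A,\eta}(1)$ indices $n\le Ad$ with $|p_n|\ge\eta d$, and all of them satisfy $n\gg_{A,\eta}d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the second statement of Lemma~\ref{L:res} with $N=2d$. Lemma~\ref{L:double} with $X=d$ gives $H_{Ad}(p)\ll_A\E d$ for every fixed $A$, which is (ii) for $m=1$.

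For $m>1$, take the integer polynomial with roots $\zeta\alpha_i$, where $\zeta^m=1$ and $\zeta\ne1$. By nondegeneracy, none of these roots is an $\alpha_j$. Its power sums are $(m-1)p_n$ if $m\mid n$ and $-p_n$ otherwise. Let $p'$ be the restriction of $p$ to multiples of $m$. Lemma~\ref{L:res} with $N=2Ad$ gives $m\|p'\|^2-\|p\|^2\ll md$. This proves the first bound in (ii), and the second follows from \eqref{eq:r}.

Taking $m=n$, we get a quantitative case of Bilu's equidistribution theorem \cite{Bi}:
\begin{equation}\label{eq:bilu}
p_n^2\ll_Ad\log d+nd\qquad(n\le Ad).
\end{equation}
This gives the last claim of (iii). Now suppose that $n_1<\dots<n_M\le Ad$ lie in an interval of length $\epsilon d$, with $\epsilon\le1$, and that $|p_{n_j}|\ge\eta d$ for all $j$. Put $g(z)=\sum_j\operatorname{sign}(p_{n_j})z^{n_j-n_1}$. Then
\[ (M\eta d)^2\le\Big|\sum_i\alpha_i^{n_1}g(\alpha_i)\Big|^2\ll_Ad\sum_i|g(\alpha_i)|^2. \]
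On $|z|\le R$, the subharmonic function $|g|^2$ is at most the harmonic extension of its boundary values, which is $\sum_{j,k}\pm R^{n_j+n_k-2n_1}\re\,(z/R)^{|n_j-n_k|}$. Summing over the $\alpha_i$ and using \eqref{eq:bilu} gives $M^2\eta^2\ll_AM+M^2\sqrt\epsilon$. For small $\epsilon=\epsilon(A,\eta)$ this bounds $M$, and (iii) follows.
\end{proof}

\subsection{Averaging over powers}

The sequences $(p_{\ell n})_n$, for different primes $\ell$, cannot have large positive correlation. Their average therefore has small energy. The next lemma replaces this average by a Gauss sequence.

\begin{lemma}\label{L:average}
There is an absolute $T_0$ with the following property. For $T_0\le T\le d$, there are a set $\mathcal L$ of primes in $[T,2T]$ and an integer $c\ge1$, with $c\,|\mathcal L|\le2T$, such that $w=p+c\sum_{\ell\in\mathcal L}p^{(\ell)}$ satisfies
\[ H_{d/T}(w)\ll\Big(\frac{\E\log T}T+T\Big)d,\qquad\text{while}\qquad H_{d/T}(p^{(\ell)})\ll\Big(\frac\E T+1\Big)\frac dT\quad(\ell\in\mathcal L). \]
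The implied constants do not depend on $T$.
\end{lemma}

\begin{proof}
The second bound follows from \eqref{eq:root} and Lemma~\ref{L:first}(ii). Since $\sum_{T\le\ell\le2T}1/\ell\gg1/\log T$, we can choose $c\ll\log T$ and $\mathcal L$ so that the numbers $t_\ell=c/\ell$ have sum in $[1-c/T,1]$. Let $z^\ell$ be the sequence $(p_{\ell n})_n$. By \eqref{eq:root},
\[ w=\Big(1-\sum t_\ell\Big)p+\sum t_\ell\,p^{[\ell]}+\sum t_\ell z^\ell. \]
The first two terms have energy $O((\E/T+1)d)$.

For the third, use the form with parameters $2d/T$ and $R^{2T}$, which is $\gg H_{d/T}$. We have $\|z^\ell\|^2\le\ell H_{4d}(p;\ell)\ll(\E+T)d$. For $\ell\ne\ell'$, the numbers $\alpha^\ell$ and $\alpha^{\ell'}$ have different houses, so they are not conjugate. Lemma~\ref{L:res} then gives $\langle z^\ell,z^{\ell'}\rangle\le O(Td)$. Hence $\|\sum t_\ell z^\ell\|^2\ll(c/T)(\E+T)d+Td$.
\end{proof}

\subsection{Multiples of a prime power}

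Put $r_0=(\log d)/1000$ and $D(r)=D_{2d}(p^{[r]})$. Note that $D(r)=0$ for $r>2d$.

\begin{proposition}\label{P:cells}
For $r\ge r_0$ we have $D(r)\ll d$. For every $\epsilon>0$ there is $C_\epsilon\ge1$ so that, for large $d$,
\[ \sum_{r\ge r_0}\Lambda(r)D(r)\le(\epsilon\E+C_\epsilon)\,d\log d. \]
\end{proposition}

\begin{proof}
For $r\ge r_0$, Lemma~\ref{L:first} gives
\begin{equation}\label{eq:bounded}
H_{Ad}(p^{[r]})\ll_Ad.
\end{equation}
The first claim follows from Theorem~\ref{T:approx}(a).

Fix a large constant $T$, put $X=d/T$ and $Y=2d$, and take $w$ from Lemma~\ref{L:average}. Let $\eta'>0$ be small in terms of $T$. Call $r\ge r_0$ \emph{bad} if $r\le2d$ and one of the following holds:
\begin{enumerate}
\item $r$ is a power of a prime in $\mathcal L$;
\item $|p^{[r]}_n|>\eta'd$ for some $n\le4Td$;
\item $H_X(w^{[r]})>d$.
\end{enumerate}
The sum of $\Lambda(r)$ over the first kind is $O_T(\log d)$. For the second kind, $r$ divides $n$, and some divisor $n'$ of $n$ has $|p_{n'}|\ge\eta'd/2$. By Lemma~\ref{L:first}(iii) there are only $O_T(1)$ such $n$, so the sum is again $O_T(\log d)$. For the third kind, \eqref{eq:cover} bounds the sum by $O(H_X(w)\log d/d)$. Since $D(r)\ll d$,
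\[ \sum_{r\text{ bad}}\Lambda(r)D(r)\ll\Big(\frac{\E\log T}T+O_T(1)\Big)d\log d. \]

Let $r\in[r_0,2d]$ not be bad. For $\ell\in\mathcal L$ we have $\ell\nmid r$, so the sequence $y^{r,\ell}=(p^{[r]})^{(\ell)}$ equals $(p^{(\ell)})^{[r]}$, and
\[ w^{[r]}=p^{[r]}+c\sum_{\ell\in\mathcal L}y^{r,\ell}. \]
By \eqref{eq:root} and \eqref{eq:bounded}, the sequences $w^{[r]}$ and $y^{r,\ell}$ have energy $O_T(X)$ up to $Y$. Their terms up to $Y$ are $O_T(\eta'X)$. So Theorem~\ref{T:approx}(b) applies to them once $\eta'$ is small. Moreover $H_X(w^{[r]})\le TX$ and $H_X(y^{r,\ell})\le4H_{2d}(p^{[r]})/\ell\ll X$. Thus
\[ D(r)\ll T^{1/3}H_X(w^{[r]})+c\sum_{\ell\in\mathcal L}H_X\big((p^{(\ell)})^{[r]}\big), \]
with a constant independent of $T$. By \eqref{eq:cover} and Lemma~\ref{L:average}, these $r$ contribute
\[ \ll\big(\E\,T^{-2/3}\log T+T^{4/3}\big)\,d\log d. \]
Taking $T$ large in terms of $\epsilon$ completes the proof.
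\end{proof}

\section{Bounding the energy}

This section is devoted to the following theorem.

\begin{theorem}\label{T:energy}
There is $C=C(P)$ so that every $\alpha\in\A_P^\circ$ of degree $d$ satisfies
\[ \sum_{n\le d}\frac{\operatorname{Tr}(\alpha^n)^2}n\le Cd. \]
\end{theorem}

We may assume $\E\ge T_0^2$. Fix $\epsilon>0$ and put $\Delta=\epsilon\E+C_\epsilon$. The implied constants in this section do not depend on $\epsilon$. Let
\[ \sigma=\sum_qe_q\bc_q \]
be a cyclotomic sequence of \emph{least} degree that agrees with $p$ up to $2d$. We use the form $\langle\ ,\ \rangle=\langle\ ,\ \rangle_{2d,R}$, which does not distinguish $p$ from $\sigma$. By Lemma~\ref{L:res}, there is $C_1=C_1(P)$ with
\begin{equation}\label{eq:signs}
\langle p,\bc_q\rangle\le C_1\varphi(q),\qquad\langle\bc_q,\bc_{q'}\rangle\le C_1\frac{\varphi(q)\varphi(q')}d\quad(q\ne q').
\end{equation}

\subsection{The distribution of orders}

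Let $m_r$ be the mass of $\sigma$ on the orders divisible by $r$. By Chebyshev's bound,
\begin{equation}\label{eq:cheb}
\sum_{r\mid n,\ r\ge2r_0}\Lambda(r)\ge0.01\log d\qquad\text{whenever }n>d^{0.02}.
\end{equation}

\begin{lemma}\label{L:orders}
The sequence $\sigma$ has the following properties.
\begin{enumerate}
\item[(a)] Its degree and all of its orders are at most $d^{1+o(1)}$, and $\sum_{q>Q}|e_q|\le d^{1+o(1)}/Q$ for $Q\ge1$.
\item[(b)] Its mass on orders at most $d^{0.49}$ is at most $d^{0.995+o(1)}$.
\item[(c)] Its mass on orders at most $d^{0.58}$ is $O(d(\log d)^{0.9})$.
\item[(d)] For $r\ge2r_0$ we have $m_r\ll d$. Also $\sum_{r\ge2r_0}\Lambda(r)m_r\ll\Delta d\log d$, and $\deg\sigma\ll\Delta d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Theorem~\ref{T:approx}(a) and Lemma~\ref{L:first} give $\deg\sigma\le d^{1+o(1)}$. The rest of (a) follows from $\varphi(q)=q^{1-o(1)}$, and holds for any cyclotomic sequence of degree $d^{1+o(1)}$. By the divisor bound, the exponents of such a sequence satisfy $\sum_{k>Z}|a_k|\le d^{1+o(1)}/Z$. So for any $Z\ge1$, its mass on orders at most $Q$ is at most
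\begin{equation}\label{eq:lowmass}
\sum_k|a_k|\min\{k,Q\tau(k)\}\le\sum_{k\le Z}k|a_k|+d^{1+o(1)}Q/Z.
\end{equation}
For (b), take $Z=d^{0.495}$ and note that
\[ \sum_{k\le Z}k|a_k|\le Z\sum_{n\le Z}\frac{|p_n|}n\ll Z\sqrt{H_d(p)\log d}\le d^{0.995+o(1)}. \]

For (c), apply Lemma~\ref{L:average} with $T=\sqrt\E$. Theorem~\ref{T:approx}(a) gives
\[ D_{d/T}(w)\ll\E^{5/6}(\log\E)^{4/3}d,\qquad D_{d/T}(p^{(\ell)})\ll\E^{1/6}d. \]
So $p$ agrees up to $d/T$ with a cyclotomic $\sigma'$ of degree $O(\E^{0.9}d)$. By \eqref{eq:lowmass} with $Z=d/T$, the mass of $\sigma-\sigma'$ on orders at most $d^{0.58}$ is at most $d^{0.58+o(1)}$. This proves (c).

For (d) we use minimality. Let $r=\ell^j$, and let $\sigma''$ be an approximation to $p^{[r]}$ up to $2d$ of degree $D(r)$. Then $\pi_{\ell,j-1}\sigma+\sigma''$ also agrees with $p$ up to $2d$. By \eqref{eq:contract},
\[ m_r-\frac{m_r-m_{r\ell}}{\ell-1}\le D(r). \]
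Thus $m_r\le2D(r)$ if $\ell$ is odd, and $m_{2r}\le D(r)$ if $\ell=2$. The first two claims now follow from Proposition~\ref{P:cells}. The third follows from the second, together with (b) and \eqref{eq:cheb}.
\end{proof}

\subsection{A maximum principle}

We will show that $\sigma^+$ has little energy. The orders near $\sqrt d$ require a separate argument, for which we need lower bounds to go with \eqref{eq:signs}. Let $\rho(q,q')$ be the logarithm of the absolute value of the resultant of the $q$th and $q'$th cyclotomic polynomials. For $q<q'$, it equals $\varphi(q)\Lambda(q'/q)$ if $q\mid q'$, and $0$ otherwise \cite{Ap}.

\begin{lemma}\label{L:gram}
For $q\ne q'$,
\[ \langle\bc_q,\bc_q\rangle\ge\varphi(q)\big(\log(d/q)-O(1)\big)-O(q^2/d),\qquad
\langle\bc_q,\bc_{q'}\rangle\ge-\rho(q,q')-O(qq'/d). \]
Moreover $|\langle\bc_q,\bc_{q'}\rangle|\ll\tau(q)\tau(q')\gcd(q,q')\log d$.
\end{lemma}

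\begin{proof}
The last bound follows from $0\le\langle\bu_k,\bu_{k'}\rangle\ll\gcd(k,k')\log d$ by M\"obius inversion.

Let $N=2d$. For a root of unity $\xi\ne1$, the number
\[ f(\xi)=-\log|1-\xi|-\kappa_N(\xi/R^2)+\log R+1/N \]
is nonnegative by \eqref{eq:point}. Put $\Gamma(s)=\sum_{1\le j\le s}(1-j/s)^2P^{-4j/s}/j$. Subtracting the harmonic sum leaves a Riemann sum for a function of bounded variation. So for $s\ge1$ we have $\Gamma(s)=\log s+\gamma_0+O(1/s)$, with $\gamma_0$ constant. The lower bound in this estimate also holds for $0<s<1$. Hence, for every $M$,
\[ \sum_{\xi^M=1,\ \xi\ne1}f(\xi)=-\log M-\Gamma(N/M)+\Gamma(N)+O(M/d)\ll M/d. \]
Take $M=\operatorname{lcm}(q,q')$, allowing $q=q'$. Each $M$th root of unity is a quotient of a $q$th root by a $q'$th root in $\gcd(q,q')$ ways. So the sum of $f(\xi/\xi')$ over pairs of distinct primitive roots is $O(qq'/d)$.

Now $\langle\bc_q,\bc_{q'}\rangle$ is the sum of $\kappa_N(\xi\overline{\xi'}/R^2)$ over all pairs of primitive roots. This gives the second bound. For the first, the diagonal contributes $\varphi(q)\Gamma(N)$, and the discriminant of the $q$th cyclotomic polynomial divides $q^{\varphi(q)}$.
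\end{proof}

\begin{lemma}\label{L:deep}
The mass of $\sigma^+$ on orders at most $d^{0.55}$ is at most $d^{0.97+o(1)}$.
\end{lemma}

\begin{proof}
Let $Q=d^{0.58}$ and $e_q^+=\max\{e_q,0\}$. Fix $q\le Q$ with $e_q\ge1$, and expand
\[ \sum_{q'}e_{q'}\langle\bc_{q'},\bc_q\rangle=\langle p,\bc_q\rangle\le C_1\varphi(q). \]
For $q'\le Q$, use the lower bounds of Lemma~\ref{L:gram} when $e_{q'}>0$, and \eqref{eq:signs} when $e_{q'}<0$. By Lemma~\ref{L:orders}(c), the errors of size $qq'/d$ add up to
\[ \ll\frac qd\sum_{q'\le Q}|e_{q'}|q'\ll\varphi(q)(\log\log d)^2(\log d)^{0.9}=o(\varphi(q)\log d). \]
For $q'>Q$, use the last bound of Lemma~\ref{L:gram}. Dividing by $\varphi(q)$ and using $e_q\ge1$, we obtain
\begin{multline}\label{eq:max}
e_q\big(\log(d/q)-o(\log d)\big)\le\sum_{r\le Q/q}\Lambda(r)e^+_{qr}+\sum_{r\mid q}\Lambda(r)\frac{\varphi(q/r)}{\varphi(q)}e^+_{q/r}\\
+\frac{d^{o(1)}}q\sum_{q'>Q}|e_{q'}|\gcd(q,q').
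\end{multline}

Let $u(q)$ be the coefficient of $q^{-s}$ in $\zeta(s)^{3/2}$. Then $1\le u(q)\le\tau(q)$ and $u(qr)\le u(q)u(r)$. Logarithmic differentiation and Mertens' theorem give
\[ \sum_{r\mid q}\Lambda(r)u(q/r)=\tfrac23u(q)\log q,\qquad\sum_{r\le s}\frac{\Lambda(r)u(r)}{\varphi(r)}=\tfrac32\log s+O(1). \]
Multiply \eqref{eq:max} by $u(q)$ and sum over the $q\le Q$ with $e_q\ge1$. Since $\varphi(qr)\ge\varphi(q)\varphi(r)$, the first two sums on the right contribute at most
\[ \sum_{q\le Q}e_q^+u(q)\left(\tfrac23\log q+\tfrac32\log(Q/q)+O(1)\right). \]
This can be absorbed on the left, because for $q\le Q$
\[ \log(d/q)-\tfrac23\log q-\tfrac32\log(Q/q)\ge\log d-\tfrac53\log Q=\tfrac1{30}\log d. \]
Finally $\sum_{q\le Q}\gcd(q,q')/q\ll\tau(q')\log d$. So Lemma~\ref{L:orders}(a) gives
\[ \sum_{q\le Q}e_q^+\le d^{o(1)}\sum_{q'>Q}|e_{q'}|\le d^{0.42+o(1)}, \]
and the lemma follows.
\end{proof}

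\begin{proposition}\label{P:plus}
We have $\|\sigma^+\|^2\ll\Delta d$.
\end{proposition}

\begin{proof}
Write $\|\sigma^+\|^2=\langle p,\sigma^+\rangle+\langle\sigma^-,\sigma^+\rangle$. The first term is at most $C_1\deg\sigma\ll\Delta d$. The second is the sum of $|e_qe_{q'}|\langle\bc_q,\bc_{q'}\rangle$ over the pairs with $e_q>0>e_{q'}$. We bound it from above in three ranges.

If $q\le d^{0.55}$ or $q'\le d^{0.49}$, use \eqref{eq:signs}. By Lemmas~\ref{L:deep} and \ref{L:orders}(a,b), these pairs contribute at most $d^{0.995+o(1)}$.

If $q>d^{0.55}$, $q'>d^{0.49}$ and $\gcd(q,q')\le d^{0.02}$, use the last bound of Lemma~\ref{L:gram}. By Lemma~\ref{L:orders}(a), these pairs contribute at most $d^{0.45+0.51+0.02+o(1)}=d^{0.98+o(1)}$.

The remaining pairs have $\gcd(q,q')>d^{0.02}$. By \eqref{eq:signs}, \eqref{eq:cheb} and Lemma~\ref{L:orders}(d), they contribute at most
\[ \frac{100\,C_1}{d\log d}\sum_{r\ge2r_0}\Lambda(r)m_r^2\ll\Delta d.\qedhere \]
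\end{proof}

\subsection{The negative part}

\begin{proof}[Proof of Theorem~\ref{T:energy}]
Given a multiset of complex numbers, take the union of its preimages under $z\mapsto-z$, $z\mapsto z^2$ and $z\mapsto-z^2$. On power sums this is the linear operator $\mathcal B$ given by
\[ (\mathcal Bx)_n=\begin{cases}x_n+4x_{n/2}&\text{if }4\mid n,\\(-1)^nx_n&\text{otherwise.}\end{cases} \]
The weights in our form decrease with $n$, so $\|\mathcal Bx\|\ll\|x\|$.

No conjugate of $\alpha$ equals $-\alpha_i$, by nondegeneracy. None equals $\pm\alpha_i^2$, since $\house(\alpha)>1$. Lemma~\ref{L:res} therefore gives $\langle p,\mathcal Bp\rangle\le O(d)$.

In contrast, every root of unity $\xi$ is conjugate to one of $-\xi$, $\xi^2$, $-\xi^2$. These three cases occur when its order is divisible by $4$, odd, or twice an odd number, respectively. So $\nu=\mathcal B\sigma^--\sigma^-$ is a nonnegative combination of the $\bc_q$, of degree $4\deg\sigma^-$. By \eqref{eq:signs}, $\langle p,\nu\rangle\le O(\Delta d)$.

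Up to index $2d$ we have $\mathcal Bp=p+(\mathcal B\sigma^+-\sigma^+)-\nu$. Pairing with $p$ and using Proposition~\ref{P:plus},
\[ \|p\|^2\ll\Delta d+\|p\|\sqrt{\Delta d}. \]
Hence $\|p\|^2\ll\Delta d$. Since $\|p\|^2\gg H_d(p)$, this says that $\E\le C_2(\epsilon\E+C_\epsilon)$, where $C_2$ depends only on $P$. Taking $\epsilon=1/(2C_2)$ bounds $\E$.
\end{proof}

\section{Finitely many polynomials}

Recall that $F(t)=\prod_i(1-\alpha_it)$.

\begin{proposition}\label{P:sparse}
There are nonzero $G,W\in\Z[t]$ of length $O(1)$ and degree $O(d)$, and polynomials $Q^+,Q^-\in\Z[t]$ whose roots are all roots of unity, such that $GQ^+=WFQ^-$.
\end{proposition}

\begin{proof}
By Theorem~\ref{T:energy}, Lemma~\ref{L:first}(ii) and Theorem~\ref{T:approx}(a), the sequence $p$ agrees up to $2d$ with a cyclotomic $\sigma$ of degree $O(d)$. Put $Q^\pm=\exp(-\sum\sigma_n^\pm t^n/n)$ and $N=d+\deg\sigma=O(d)$. Let $b_k$ be the exponents of $y=p-\sigma$, so that
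\[ \frac{Q^+}{FQ^-}=\prod_{k>2d}(1-t^k)^{-b_k}. \]
The numerator and denominator on the left have degree at most $N$.

We claim that $\sum_{n\le5N}y_n^2\ll d^2$. The corresponding bound for $p$ is Lemma~\ref{L:first}(ii). For $\sigma$, let $\nu=\sigma^++\sigma^-$. Inequality \eqref{eq:abs}, which holds for any degree, gives $\sum_{n\le d}\nu_n^2\ll d^2$ when $X=2d$. Positivity of the Poisson kernel and Lemma~\ref{L:double} then give
\[ 2\sum_n\sigma_n^2e^{-n/d}\le(\deg\nu)^2+2\sum_n\nu_n^2e^{-n/d}\ll d^2. \]
This proves the claim.

In the formula $kb_k=\sum_{j\mid k}\mu(j)y_{k/j}$ with $k\le5N$, only bounded $j$ contribute. Hence $\sum_{k\le5N}b_k^2\ll1$. The $b_k$ are integers and vanish for $k\le2d$. It follows that
\[ \frac{Q^+}{FQ^-}\equiv S(t)\pmod{t^{5N}} \]
for some $S\in\Z[t]$ of length $O(1)$.

We finish with a F\o lner set argument. Let $\mathcal K\subset\Z/N\Z$ be the set of residues of the degrees of the terms of $S$. The $j$-fold sumset of $\mathcal K$ has at most $(j+1)^{|\mathcal K|}$ elements. So one of these sumsets $\Omega$ satisfies $|\Omega|=O(1)$ and $|\Omega+\mathcal K|\le2|\Omega|$.

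Look for $G$ supported on the $4|\Omega|$ degrees in $[0,4N)$ whose residues lie in $\Omega$, such that $GS$ has no terms with degree in $[4N,5N)$. This is a homogeneous system of at most $2|\Omega|$ linear equations with bounded integer coefficients. It therefore has a nonzero bounded integer solution. Let $W$ be the part of $GS$ of degree less than $4N$. Then $GQ^+-WFQ^-$ is divisible by $t^{5N}$ and has degree less than $5N$, so it is zero.
\end{proof}

Proposition~\ref{P:sparse} already shows that $F$ divides a polynomial of bounded length. To remove the other noncyclotomic factors, we follow Filaseta, Granville and Schinzel \cite{FGS} in using the theorem below; see \cite[Appendix]{Sc}.

\begin{theorem}[Bombieri--Zannier]\label{T:BZ}
Let $\mathbf G,\mathbf W\in\Q[x_1,\dots,x_k]$ be coprime. There is a finite set of nonzero vectors in $\Z^k$ with the following property. If $\bn\in\Z^k$, and if $\mathbf G(t^{\bn})$ and $\mathbf W(t^{\bn})$ have a common root that is neither zero nor a root of unity, then $\bn$ is orthogonal to one of these vectors.
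\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Introduce one variable for each term of $G$ and of $W$. Proposition~\ref{P:sparse} becomes
\begin{equation}\label{eq:final}
\mathbf G(t^{\bn})\,Q^+=\mathbf W(t^{\bn})\,FQ^-\ne0,
\end{equation}
where $|n_i|\ll d$ and the pair $(\mathbf G,\mathbf W)$ belongs to a finite set depending only on $P$.

We may cancel the greatest common divisor of $\mathbf G$ and $\mathbf W$ in the Laurent polynomial ring, since its specialization is nonzero. Suppose that the two specializations still have a common root that is neither zero nor a root of unity. After clearing monomials, Theorem~\ref{T:BZ} places $\bn$ in one of finitely many sublattices of smaller rank. Writing $\bn$ in a fixed basis of that sublattice gives \eqref{eq:final} with fewer variables. The new pair again lies in a finite set, and the new exponents are again $O(d)$.

After boundedly many steps there is no such common root. Then \eqref{eq:final} shows that every nonzero root of $\mathbf W(t^{\bn})$ is a root of unity. Hence $\mathbf G(t^{\bn})$ equals $F$ up to constant, monomial and cyclotomic factors. The minimal polynomial $t^dF(1/t)$ of $\alpha$ is therefore the noncyclotomic part of $\mathbf G(t^{-\bn})$.

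Let $\F_P$ consist of the finitely many $\mathbf G$ obtained in this way, together with the minimal polynomials of the finitely many $\alpha$ whose degree was too small for the argument.
\end{proof}

\end{document}
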